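# Generic finite-time blow-up for the critical wave maps equation has a single bubble

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study finite-time blow-up of $k$-corotational wave maps into the two-sphere, for $k\ge3$ and $\dot{\mathcal H}^2$ data of arbitrary energy. We prove that every one-bubble blow-up is stable, and that every other blow-up becomes a one-bubble blow-up after an arbitrarily small perturbation of the data. Finite-time bubble towers are therefore nowhere dense, and the generic singularity is the one found by Raphaël and Rodnianski. The data that form $J$ bubbles at a prescribed time make up Lipschitz manifolds of codimension exactly $J$. The proof uses a multi-bubble Morawetz estimate with a weight built from the energy density of the solution. This estimate needs no smallness in $\dot{\mathcal H}^2$.

## 1. Introduction

A map $(\sin u\cos k\theta,\sin u\sin k\theta,\cos u)$ from $\mathbb R^{1+2}$ to $\mathbb S^2$, with $u=u(t,r)$, is a *$k$-corotational wave map* if
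$$\Box u+k^2\frac{f(u)}{r^2}=0,\qquad f(u)=\tfrac12\sin 2u,\quad \Box=\partial_{tt}-\Delta,\quad \Delta=\partial_{rr}+\tfrac1r\partial_r. \tag{1.1}$$
The conserved energy of $\boldsymbol u=(u,u_t)$,
$$E[\boldsymbol u]=\frac12\int_0^\infty\Big(u_t^2+u_r^2+k^2\frac{\sin^2u}{r^2}\Big)r\,dr,$$
is invariant under scaling. Let $\mathcal E_{0,m}$ be the set of finite energy data with $u(0)=0$ and $u(\infty)=m\pi$. Up to sign and multiples of $\pi$, the nonconstant static solutions of finite energy are the *bubbles* $Q_\lambda=Q(\cdot/\lambda)$, where $Q(r)=2\arctan r^k$.

Struwe [22] showed that a singularity must concentrate a bubble. The soliton resolution theorem of Jendrej and Lawrie [10, Theorem 1] (see also [6] for $k=1$) is more precise. If a solution in $\mathcal E_{0,m}$ has maximal time $T_+<\infty$, then there are $J\ge1$, signs $\iota_j$, continuous scales $\lambda_j(t)$ and $\boldsymbol u^*\in\bigcup_{m'}\mathcal E_{0,m'}$ such that, as $t\to T_+$,
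$$\Big\|\boldsymbol u(t)-\sum_{j=1}^J\iota_j(Q_{\lambda_j(t)},0)-\boldsymbol u^*\Big\|_{\dot{\mathcal H}^1}+\frac{\lambda_1(t)}{T_+-t}+\sum_{j\ge2}\frac{\lambda_j(t)}{\lambda_{j-1}(t)}\to0. \tag{1.2}$$

Many scenarios allowed by (1.2) have been constructed. One-bubble blow-up was observed numerically in [2] and established in [16, 20, 19]. For $k\ge2$, Raphaël and Rodnianski [19] found an open set of data near $Q$ for which $\lambda_1\sim c_k(T_+-t)|\log(T_+-t)|^{-1/(2k-2)}$. Solutions with $J\ge2$ are called *bubble towers*. Finite-time towers were built for $k=2$ by Jendrej and Krieger [9] and by Krieger and Palacios [15]. Infinite-time towers were built for $k\ge3$ by Jendrej [8] and by Hwang and Kim [7].

These results leave open which singularities a typical large solution forms. We answer this question for $k\geq 3$.

### 1.1. Main results

Fix $k\ge3$ and $m\in\mathbb Z$. Let $\mathcal X=\mathcal E_{0,m}\cap\dot{\mathcal H}^2$, with the distance of $\dot{\mathcal H}^1\cap\dot{\mathcal H}^2$. Let $\mathcal B\subset\mathcal X$ be the set of data with $T_+<\infty$, and let $\mathcal B_J\subset \mathcal B$ consist of those with $J$ bubbles in (1.2).

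**Theorem 1.1** (Generic blow-up has one bubble).

1. *The set $\mathcal B_1$ is open in $\mathcal X$, and $T_+$ is continuous on it.*
2. *The set $\mathcal B_1$ is dense in $\mathcal B$. In particular, $\bigcup_{J\ge2}\mathcal B_J$ lies in $\partial\mathcal B_1$ and is nowhere dense.*
3. *For every $J\ge1$ and $T>0$, the set $\{\boldsymbol u_0\in\mathcal B_J:T_+=T\}$ is a nonempty countable union of Lipschitz submanifolds of $\mathcal X$ of codimension $J$.*

Here a Lipschitz submanifold is a set that becomes a closed linear subspace in local bi-Lipschitz charts.

The first step of the proof places every solution from $\mathcal B$ in an explicit regime. Put $\kappa=\|r\partial_rQ\|_{L^2}^2=2\pi/\sin(\pi/k)$ and $\omega=8k^2/\kappa$.

**Theorem 1.2** (Signs and scales). *For data in $\mathcal B_J$, the signs in (1.2) alternate and*
$$\lambda_j(t)=(\gamma_j+o(1))\frac{T_+-t}{|\log(T_+-t)|^{\beta_j}},$$
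*where $\beta_1=\frac1{2k-2}$, $\gamma_1=(4^k\beta_1/\omega)^{\beta_1}$, and for $j\ge2$*
$$(k-2)\beta_j=k\beta_{j-1}+1,\qquad \gamma_j^{k-2}=\beta_j\gamma_{j-1}^k/\omega .$$

**Remark 1.3** (Scope). Together, the theorems say that an open dense subset of $\mathcal B$ blows up with one bubble at the rate of [19]. One of the $J$ conditions in Theorem 1.1(3) only fixes the blow-up time. Stability and genericity refer to the corotational class and to the topology of $\mathcal X$. We make no claim about $k\le2$, about the energy topology, or about global solutions.

**Remark 1.4** (On difficulty and novelty). Our starting point is the multi-bubble Morawetz functional of Hwang and Kim [7], a weighted sum of one-bubble functionals of Rodnianski–Sterbenz type [20]. In [7] it is used under a bootstrap assumption that the error is small in $\dot{\mathcal H}^2$. For an arbitrary solution, (1.2) gives no such information, and the scales could oscillate rapidly.

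We add a multiplier made from the local energy of $u$, in the spirit of ghost weights [1] and interaction Morawetz estimates [3]. It absorbs the nonlinearity using only smallness in the energy norm. We then apply the resulting estimate to arbitrary blow-up solutions, to differences of towers, and to a tower whose innermost bubble collapses early.

**Remark 1.5** (Related works). Classification starting from soliton resolution was carried out for heat flows by Kim and Merle [14] and by Jeong and Kim [13]. Jendrej, Yin and Zhao [11] excluded blow-up with smooth radiation $\boldsymbol u^*$ for $k\ge2$. Our regularity assumption is on the initial data instead. For $k=1$, smooth data admit many different rates [12]. We use a shooting argument as in [5, 7], and the test function method of [18]. Manifolds separating different dynamics were obtained for critical gKdV in [17].

### 1.2. Notation

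Constants may depend on $k$, $J$ and an upper bound for the energy. The symbol $o(1)$ refers to the small parameter in force. This is $\alpha$ in Sections 2–4, $1/s$ in Section 5, and $\eta$ in Sections 6–7. The cutoff $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

We write $\Lambda=r\partial_r$, $[h]_n=\sum_{l\le n}|\Lambda^lh|$ and $|h|_{-n}=r^{-n}[h]_n$. The measure in integrals, in $L^2$ and in $\langle\cdot,\cdot\rangle$ is $r\,dr$ unless another is displayed. We set $\|h\|_{\dot H^n}=\||h|_{-n}\|_{L^2}$ and $\dot{\mathcal H}^n=\dot H^n\times\dot H^{n-1}$.

Given a *vertex* $T$, put $\tau=T-t$, $s=-\log\tau$ and $\rho=r/\tau$. A prime on a function of time means $d/ds$. Put $\dot h=\tau h_t=(\partial_s+\Lambda)h$ and $\boldsymbol h=(h,\dot h)$. Then
$$\tau^2\Box=\partial_s^2+(2\Lambda+1)\partial_s-\rho^{-2}\mathcal D^2,\qquad \mathcal D=\sqrt{1-\rho^2}\,\Lambda. \tag{1.3}$$
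From Section 2.2 on, norms and integrals are taken in the variable $\rho\in(0,1]$, except in the proof of Proposition 3.1.

For scales $\lambda_j$ and signs $\iota_j$, set
$$\mu_j=\lambda_j/\tau=e^{a_j},\qquad \zeta_j=a_j',\qquad \mu_0=4/\mu_1,\qquad \zeta_0=-\zeta_1,\qquad \iota_0=-\iota_1,$$
$$\sigma_j=-\iota_j\iota_{j-1},\qquad q_j=\omega\mu_j^{k-2}\mu_{j-1}^{-k},\qquad q_j'=q_j\big((k-2)\zeta_j-k\zeta_{j-1}\big). \tag{1.4}$$
Thus $\sigma_1=1$. We put $q_{J+1}=0$. Finally, $\phi_j=\Lambda Q(\rho/\mu_j)$, $\Phi=\sum_{j\ge1}\phi_j$ and $\mathcal Q=\sum_{j\geq 1}\iota_jQ(\rho/\mu_j)$.

### 1.3. Strategy of proof and organization of paper

We approximate $u$ in the backward light cone by exact self-similar solutions together with their reflections across the cone. The outermost bubble interacts with its own reflection, which has scale $\mu_0$. This leads to the formal system
$$\zeta_j'=\zeta_j-\zeta_j^2+\sigma_jq_j,\qquad 1\le j\le J. \tag{1.5}$$

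Sections 2–4 control the errors in (1.5) for any solution close to a tower in the energy norm. Section 5 shows that every solution from $\mathcal B$ converges to the equilibrium $\zeta=q=0$. This equilibrium has $J$ unstable directions.

In Section 6 we show that a $J$-dimensional box in these directions contains exactly one solution that stays near the equilibrium. We also show that a solution leaving through one particular boundary point blows up earlier, with one bubble. Section 7 concludes by a degree argument.

## 2. Preliminaries

### 2.1. Cauchy theory and coercivity estimates

We use the following standard facts; see [21, 10, 19].

- Regularity in $\dot{\mathcal H}^2$ persists up to $T_+$. The flow over a fixed time is a locally bi-Lipschitz homeomorphism between open subsets of $\mathcal X$.
- The energy inside a backward light cone is nonincreasing.
- A solution continues as long as its energy in some fixed ball around $r=0$ stays below a universal constant.

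Let $\mathcal Z=\chi\Lambda Q/\langle\chi\Lambda Q,\Lambda Q\rangle$, and put $\mathcal Z_j=\mathcal Z(r/\lambda_j)$. Let $H_V=-\Delta+k^2r^{-2}f'(V)$ and $H_j=H_{Q_{\lambda_j}}$. With $A_j=-\partial_r+kr^{-1}\cos Q_{\lambda_j}$, we have $H_j=A_j^*A_j$, $A_j\phi_j=0$, and
$$A_jH_j=(-\Delta+r^{-2}V_j)A_j,\qquad V_j=k^2+1+2k\cos Q_{\lambda_j}. \tag{2.1}$$

**Lemma 2.1.** *If the ratios $\lambda_j/\lambda_{j-1}$ are small, then*
$$\begin{aligned}\langle H_{\mathcal Q}h,h\rangle&\ge c\|h\|_{\dot H^1}^2-C\sum_j\lambda_j^{-4}\langle h,\mathcal Z_j\rangle^2,\\ \|H_{\mathcal Q}h\|_{L^2}^2&\ge c\|h\|_{\dot H^2}^2-C\sum_j\lambda_j^{-6}\langle h,\mathcal Z_j\rangle^2.\end{aligned} \tag{2.2}$$
*If $\langle h,\mathcal Z_j\rangle=0$, then*
$$\int\frac{|h|_{-1}^2}{r^2(r+\lambda_j)}\lesssim\int\frac{(A_jh)^2}{r^2(r+\lambda_j)}. \tag{2.3}$$

*Proof.* The bounds (2.2) come from [10, Lemma 2.19] and [14, Lemma 2.7], and appear in this form in [7, Lemma 2.1].

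For (2.3), take $\lambda_j=1$ and write $h=\Lambda Q\,(c_0-\int_1^rA_jh/\Lambda Q\,dr')$. Let $n=r^{-1}(1+r)^{-1/2}$. For $r'$ between $1$ and $r$, we have $(n\Lambda Q)(r)\lesssim e^{-|\log(r/r')|}(n\Lambda Q)(r')$. Young's inequality in $L^2(dr/r)$ therefore bounds $n(h-c_0\Lambda Q)$ by $nrA_jh$. Orthogonality bounds $c_0$, and the definition of $A_j$ then bounds $h_r$. ∎

### 2.2. The profile and its interaction estimates

Assume that $\mu_1$ and all ratios $\mu_j/\mu_{j-1}$ are $O(\alpha)$. For $0\le i<l$,
$$\phi_i\phi_l\lesssim(\mu_l/\mu_i)^k\min(1,\rho/\mu_l,\mu_i/\rho)^{2k},\qquad(\mu_l/\mu_i)^k\lesssim\mu_l^2q_l. \tag{2.4}$$

Let $z=2\rho/(1+\sqrt{1-\rho^2})$, so that $\mathcal D=z\partial_z$. Each $Q(z/\mu)$ is an exact self-similar solution, singular at $\rho=1$; see [4, 19]. Subtracting its reflection removes the singularity:
$$P_\mu:=Q(z/\mu)-Q(\mu z/4)=\pi-2\arctan\frac{2\,\mathsf T_k(1/\rho)}{(2/\mu)^k-(\mu/2)^k}. \tag{2.5}$$
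Here $\mathsf T_k$ is the Chebyshev polynomial, and $2\mathsf T_k(1/\rho)=(z/2)^k+(z/2)^{-k}$. Define
$$P=\sum_{j=1}^J\iota_jP_{\mu_j},\qquad\Psi_j=-\partial_{a_j}P_{\mu_j},\qquad\mathcal R=\mathcal D^2P-k^2f(P),\qquad\Theta_j=\chi(2\rho)\phi_j.$$

**Lemma 2.2.** *For each $n$, on $0<\rho\le1$,*
$$[P_{\mu_j}-Q_{\mu_j}]_n\lesssim(\rho^2+\mu_j^{2k})\phi_j\lesssim\mu_j^2, \tag{2.6}$$
$$[\mathcal R]_n\lesssim\sum_{0\le i<l\le J}\phi_i\phi_l(\phi_i+\phi_l). \tag{2.7}$$
*The same bounds hold for all $a$-derivatives of $P_{\mu_j}-Q_{\mu_j}$ and $\mathcal R$. Moreover,*
$$\langle\rho^{-2}\mathcal R,\Theta_j\rangle=(\kappa\iota_{j-1}+o(1))\mu_j^2q_j+O(\mu_{j+1}^2q_{j+1}). \tag{2.8}$$

*Proof.* We have $P_\mu=Q(\ell\rho/\mu)$ with $\ell^k=2^{k-1}(1-(\mu/2)^{2k})/(\rho^k\mathsf T_k(1/\rho))$. The denominator is a polynomial in $\rho^2$. It is positive on $[0,1]$ and equals $2^{k-1}$ at $0$. Since $[\Lambda Q]_n\lesssim\Lambda Q$, this gives (2.6).

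The profile $P$ is a sum of $2J$ solutions of $\mathcal D^2A=k^2f(A)$. The sines of the reflected summands are $O(\phi_0)$, and $\phi_0\lesssim\phi_1$. For $\rho\le\frac12$, (2.7) follows by repeated use of
$$f(A)+f(B)-f(A+B)=\sin2A\sin^2B+\sin2B\sin^2A.$$
For $\rho\ge\frac12$, use (2.5) and $(\mathcal D^2-k^2)\mathsf T_k(1/\rho)=0$. They give $[\mathcal R]_n\lesssim\mu_1^{3k}\simeq\phi_0\phi_1^2$. Both arguments also apply to $a$-derivatives.

For (2.8), take $A=\iota_jQ(z/\mu_j)$ and $B=P-A$. Consider the terms of $\mathcal R\phi_j$ other than $k^2\sin2B\sin^2A\,\phi_j$. Each is bounded by a product $\phi_i\phi_j$ with $i\ne j$, times a function that is $o(1)$ in $L^1(d\rho/\rho)$. By (2.4), these terms are errors in (2.8). So is the contribution of the inner bubbles to $\sin 2B$.

Let $B^{\rm out}$ be the sum of the outer and reflected summands. At $\rho=\mu_jy$, the function $(\mu_{j-1}/\mu_j)^k\sin2B^{\rm out}$ is $O(y^k)$ and tends to $4\iota_{j-1}y^k$. Since $4\int_0^\infty(\Lambda Q)^3y^{k-1}dy=8k^2=\kappa\omega$, dominated convergence proves (2.8). ∎

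### 2.3. Decomposition

We say that $u$ is *$\alpha$-close to a tower* at time $s$ if there are signs and scales with
$$\mu_1+\max_{j\geq 2}\mu_j/\mu_{j-1}+\|(u-\mathcal Q,\dot u)\|_{\dot{\mathcal H}^1}<\alpha.$$

The matrix $\mathsf m_{ji}=\mu_j^{-2}\langle\Psi_i,\mathcal Z_j\rangle$ has diagonal entries $1+o(1)$. Its other entries are $O(\min(\mu_i/\mu_j,\mu_j/\mu_i)^k)$. Hence
$$\mathsf m=I+o(1)\quad\text{for each of the norms }\max_j\mu_j^{\ell}|c_j|,\quad|\ell|\le2. \tag{2.9}$$
By the implicit function theorem, there is a unique adjustment of $a$, of size $o(1)$, such that
$$u=P+g,\qquad\langle g,\mathcal Z_j\rangle=0\quad(1\le j\le J).$$

Along a solution in $\mathcal X$, the parameters $a$ are $C^2$ in time, and
$$\dot g=\dot u-\Lambda P+\sum_i\iota_i\zeta_i\Psi_i,\qquad\langle\dot g,\mathcal Z_j\rangle=(\zeta_j-1)\langle g,\Lambda\mathcal Z_j\rangle. \tag{2.10}$$
These relations determine $(a,\zeta,\boldsymbol g)$ as a $C^1$ function of $\boldsymbol u(t)\in\mathcal X$. This function also depends continuously on the vertex. By (1.3),
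$$\tau^2\Box g+k^2\rho^{-2}\big(f(P+g)-f(P)\big)=\sum_j\iota_j\zeta_j'\Psi_j+F_0, \tag{2.11}$$
where
$$F_0=\sum_j\iota_j\big(\zeta_j^2\partial_{a_j}\Psi_j+\zeta_j(2\Lambda+1)\Psi_j\big)+\rho^{-2}\mathcal R.$$

**Lemma 2.3.** *We have $\|\boldsymbol g\|_{\dot{\mathcal H}^1}+\mu_j|\zeta_j|+\mu_j^2|\zeta_j'|=o(1)$. In particular, $|\lambda_{j,t}|+\lambda_j|\lambda_{j,tt}|=o(1)$.*

*Proof.* Closeness to a tower gives $\|g\|_{L^\infty}\lesssim\|g\|_{\dot H^1}=o(1)$ and $\|\dot u-\Lambda P\|_{L^2}=o(1)$. So (2.10) yields
$$\sum_i\mathsf m_{ji}\iota_i\zeta_i=o(\mu_j^{-1}+|\zeta_j|).$$
By (2.9), this bounds $\zeta_j$, and then $\dot g$.

Next, test (2.11) with $\mathcal Z_j$, and use the second time derivative of the orthogonality condition to evaluate $\langle g_{tt},\mathcal Z_j\rangle$. We get
$$\sum_i\mathsf m_{ji}\iota_i\zeta_i'=o(\mu_j^{-2}+|\zeta_j'|).$$
Apply (2.9) again. ∎

## 3. Monotonicity estimate near multi-bubble

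Let $u$ be $\alpha$-close to a tower on an interval starting at $s_0$.

### 3.1. The linear estimate

For small $\delta>0$, define
$$U=\sum_{j\geq 1}\phi_j^2\big(1-\chi(\phi_j/\delta)\big),\qquad w=\int_1^2\sin^2u(t,\theta r)\,d\theta,\qquad\Omega=\rho+w.$$
We measure forcing terms by
$$\|F\|_*^2=\int\rho|F|_{-1}^2+\inf_{F_\rho=F_1+F_2}\int\big(\rho\,\Omega^{-1}F_1^2+\rho^3|F_2|_{-1}^2\big).$$
The choices $F_1=0$ and $F_2=0$ give, respectively,
$$\|F\|_*^2\lesssim\int_0^1[F]_2^2\,d\rho,\qquad\|F\|_*^2\lesssim\int\rho\,\Omega^{-1}|F|_{-1}^2\le\|F\|_{\dot H^1}^2. \tag{3.1}$$

**Proposition 3.1** (Energy–Morawetz estimate). *Let $\delta$ be small, and let $\alpha$ be small depending on $\delta$. Suppose that $\boldsymbol h\in\dot{\mathcal H}^2$, $F\in\dot H^1$ and $b_j\in\mathbb R$ are continuous in time, and that for $\rho\le1$*
$$\tau^2\Box h+\rho^{-2}(k^2-2U)h=\sum_jb_j\Psi_j+F,\qquad\langle h,\mathcal Z_j\rangle=0. \tag{3.2}$$
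*Then there are nonnegative functions $X_h$ and $M_h\in L^2_{\rm loc}$, with $X_h^2$ locally absolutely continuous, such that $X_h(s_0)\lesssim\|\boldsymbol h(s_0)\|_{\dot{\mathcal H}^2}$ and*
$$\|\boldsymbol h\|_{\dot{\mathcal H}^2}\lesssim X_h\lesssim M_h,\qquad\int\rho^{-3}(|h|_{-1}^2+\dot h^2)\lesssim M_h^2,$$
$$(X_h^2)'+cM_h^2\le C\|F\|_*^2,\qquad\mu_j^{1/2}|b_j|\lesssim M_h+\|F\|_*.$$
*The constants do not depend on $\delta$.*

*Proof.* **Step 1: Extension.** Let $\tilde F=F+\sum b_j(\Psi_j-\phi_j)$ for $\rho\le1$, and extend it by $\chi(\rho)\tilde F(1/\rho)$ for $\rho>1$. Extend $\boldsymbol h(s_0)$ boundedly in $\dot{\mathcal H}^2$. Solve, for all $r>0$,
$$h_{tt}+Hh=\tau^{-2}\Big(\sum_jb_j\phi_j+\tilde F\Big),\qquad H=-\Delta+r^{-2}(k^2-2U).$$
By finite speed of propagation, this extends the given $h$.

We now compute in the variables $(t,r)$ on the half-line. By scaling, we may assume $\tau=1$ at the time considered.

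The integrations by parts below are justified by approximation. View $h$ as a solution of $\Box h+k^2r^{-2}h\in L^1_{\rm loc}\dot H^1$, and approximate the data and the forcing by test functions. The approximate solutions are $r^k$ times smooth functions, so no boundary terms occur. The functionals $\mathcal M_{J+1}$ and $\mathcal M_{J+2}$ below, applied to this free equation, show that the approximations converge in the spacetime norms we use.

**Step 2: Weights.** Fix a smooth, concave, nondecreasing $\psi$ with $\psi(y)=y$ near $0$ and $\psi(y)=1$ for $y\ge2$. Put $\psi_j=\psi(r/\lambda_j)$ for $j\le J$. By Lemma 2.3,
$$|\partial_t\psi_j|\le\partial_r\psi_j\le\psi_j/r.$$

Let $\mathsf e(t,r)$ be the energy of $u(t)$ on $(0,r)$, and put
$$\psi_{J+1}=2E[\boldsymbol u]+\int_1^2\mathsf e(t,\theta r)\,d\theta\simeq1.$$
Since $\mathsf e_t=ru_tu_r$, we have $\mathsf e_r-|\mathsf e_t|\ge k^2\sin^2u/(2r)$. Also $r\partial_r\psi_{J+1}\le2E[\boldsymbol u]$. Therefore
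$$|\partial_t\psi_{J+1}|+w/r\le\partial_r\psi_{J+1}\le\psi_{J+1}/r. \tag{3.3}$$

Set $\phi_{J+1}=0$, $A_{J+1}=-\partial_r-k/r$, $H_{J+1}=-\Delta+k^2r^{-2}$ and $V_{J+1}=(k-1)^2$. The operator identity in (2.1) then holds for $j=J+1$. So does (2.3) with $\lambda_{J+1}=0$, as one sees by expanding the square. Define
$$M_j^2=\int\psi_jr^{-3}|h|_{-1}^2\quad(j\le J),\qquad M_{J+2}^2=\int r^{-3}h_t^2,$$
$$M_{J+1}^2=\int r^{-3}|h|_{-1}^2+\int\frac wr\big(h_{rr}^2+(A_{J+1}h_t)^2\big),\qquad M_h^2=\|\boldsymbol h\|_{\dot{\mathcal H}^2}^2+\sum_{j\le J+2}M_j^2.$$
We write Err for any term of size $O(\delta M_h^2+\|F\|_*M_h)$.

**Step 3: The forcing.** Differentiating the orthogonality condition twice and using Lemma 2.3 gives $\langle h_{tt},\mathcal Z_j\rangle=o(\lambda_j^{3/2}M_h)$. Also,
$$|\langle Hh,\mathcal Z_j\rangle|+|\langle F,\mathcal Z_j\rangle|\lesssim\lambda_j^{3/2}(M_j+\|F\|_*).$$
Testing (3.2) with $\mathcal Z_j$ and using (2.9), we get
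$$B_j:=\lambda_j^{1/2}|b_j|\lesssim M_j+\|F\|_*+o(M_h). \tag{3.4}$$
By (2.6) and (3.1), $\|\Psi_j-\phi_j\|_*=o(\lambda_j^{1/2})$. Hence $\|\tilde F\|_*\lesssim\|F\|_*+o(M_h)$.

For $v=h_t$ and for $v=\psi_jA_jh$, we have $\int(r^{-3}v^2+r^{-1}\Omega v_r^2)\lesssim M_h^2$. If $[c_1]_1+|c_2|\lesssim1$, it follows that
$$\int(\tilde F_r+c_1\tilde F/r)(v_r+c_2v/r)=\mathrm{Err}. \tag{3.5}$$
To see this, split $\chi(2r)\tilde F_r$ as in the definition of $\|\cdot\|_*$. Move the derivative off $v$ in the terms with $F_2$ and with $\tilde F/r$. Then apply Cauchy–Schwarz, noting that $\Omega\simeq1$ on $[\frac12,2]$.

**Step 4: Energy.** Let $\mathcal E=\frac12\|Hh\|_{L^2}^2+\frac12\langle Hh_t,h_t\rangle$. We have $H-H_{\mathcal Q}=O(\delta^2r^{-2})$ and $\lambda_j^{-2}\langle h_t,\mathcal Z_j\rangle=o(\|h\|_{\dot H^2})$. So $\mathcal E\simeq\|\boldsymbol h\|_{\dot{\mathcal H}^2}^2$ by (2.2). Its derivative is
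$$\mathcal E_t=\langle\tilde F,Hh_t\rangle+\sum_jb_j\langle H\phi_j,h_t\rangle+\langle H_th,Hh\rangle+\tfrac12\langle H_th_t,h_t\rangle.$$

The first term is Err by (3.5). So is the second, by (3.4) and
$$\|r^{3/2}H\phi_j\|_{L^2}^2\lesssim\int_0^\infty\Big(\delta^4+\sum_{i\ne j}\phi_i^4\Big)\phi_j^2\,dr\lesssim\delta^4\lambda_j.$$
Finally, $[r^3H_t]_1=o(1)$, so one integration by parts shows that the last two terms are $o(M_h^2)$. Thus $\mathcal E_t=\mathrm{Err}$.

**Step 5: Morawetz functionals.** For $j\le J+1$, put $v=r^{1/2}A_jh$ and $\bar v=r^{1/2}A_jh_t$. Define
$$\mathcal M_j=\int_0^\infty\psi_j\bar v\,v_r\,dr,\qquad\mathcal M_{J+2}=-\int r^{-3}hh_t.$$
All these functionals are $O(\|\boldsymbol h\|_{\dot{\mathcal H}^2}^2)$. We claim that
$$\frac d{dt}\mathcal M_j+cM_j^2\le C\sum_{i<j}M_i^2+\mathrm{Err},\qquad1\le j\le J+2. \tag{3.6}$$
This triangular structure is the one found in [7].

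Let $j\le J+1$. By (2.1),
$$\begin{aligned}\frac d{dt}\mathcal M_j={}&\int_0^\infty\Big\{\partial_t\psi_j\,\bar vv_r-\tfrac12\partial_r\psi_j(\bar v^2+v_r^2)+\tfrac12\partial_r\Big(\psi_j\frac{V_j-1/4}{r^2}\Big)v^2\Big\}dr\\&+\int_0^\infty\psi_jv_r\,r^{1/2}A_j\Big(r^{-2}G_jh+\sum_ib_i\phi_i+\tilde F\Big)dr\\&+\int_0^\infty\psi_j\big\{r^{-3/2}n_jh_tv_r+\bar v\,\partial_r(r^{-3/2}n_jh)\big\}dr,\end{aligned}$$
where $G_j=2(U-\phi_j^2)$ and $n_j=r^2\partial_tA_j$.

*First line.* The potential $V_j$ is nonincreasing and at least $(k-1)^2$. By the weight inequalities of Step 2 and (2.3), this line is at most $-cM_j^2$.

*Second line.* The term with $\tilde F$ is Err by (3.5). Next,
$$r^{1/2}A_j(r^{-2}G_jh)=r^{-2}G_jv-r^{1/2}\partial_r(r^{-2}G_j)h.$$
After integration by parts, the term with $G_j$ is therefore bounded by
$$\int\psi_j[G_j]_2\,r^{-3}|h|_{-1}^2\lesssim\int\psi_j\Big(\delta^2+\sum_{i\ne j}\phi_i^2\Big)r^{-3}|h|_{-1}^2\lesssim\sum_{i<j}M_i^2+\delta M_h^2.$$
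Here we used $\phi_i^2\lesssim\psi_i$ for $i<j$, and $\psi_j\phi_i^2=o(1)$ for $i>j$.

The term with $b_j\phi_j$ vanishes. For $i\ne j$, integration by parts bounds the term with $b_i\phi_i$ by
$$|b_i|\Big(\int_0^\infty\psi_j\phi_i^2\,dr\Big)^{1/2}M_j.$$
This is $O(B_iM_j)$ for $i<j$ and $o(B_iM_j)$ for $i>j$. Now use (3.4) and Young's inequality.

*Third line.* We have $[n_j]_2=o(1)$. The two terms of highest order add up to $-\int\psi_jr^{-2}n_j\partial_r(h_th_r)$. Integrate by parts here and in the remaining term containing $h_{tr}h$. The whole line is then $o(1)\int r^{-3}|h_t||h|_{-1}=\mathrm{Err}$.

This proves (3.6) for $j\le J+1$. For $j=J+2$, the equation gives
$$\frac d{dt}\mathcal M_{J+2}+M_{J+2}^2=\Big\langle Hh-\sum_ib_i\phi_i-\tilde F,\,r^{-3}h\Big\rangle\lesssim\Big(M_{J+1}+\sum_iB_i+\|\tilde F\|_*\Big)M_{J+1},$$
and (3.6) follows from (3.4).

**Step 6: Conclusion.** Set $X_h^2=\tau^2(\mathcal E+\sum_j\vartheta^j\mathcal M_j)$, with $\vartheta>0$ small and independent of $\delta$. The factor $\tau^2$ contributes $-2X_h^2$ to $(X_h^2)'$. Steps 4 and 5 therefore give $(X_h^2)'+cM_h^2\le\mathrm{Err}$. For small $\delta$, this and (3.4) prove the proposition. ∎

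### 3.2. The nonlinear estimate

We need two pointwise bounds. First, by (2.4) and (2.6),
$$[U-k^2\sin^2P]_2\lesssim\min(\delta,\Phi)^2. \tag{3.7}$$
Second,
$$\Phi(\rho)^2\lesssim\Omega(\rho)+\sup_{[\rho,2\rho]}g^2,\qquad\rho\le\tfrac12. \tag{3.8}$$

To prove (3.8), take any sequence of configurations and radii with $\alpha\to0$. Along a subsequence, $\sin\mathcal Q(\theta\rho)/\Phi(\rho)$ converges uniformly for $\theta\in[1,2]$. The limit is either a nonzero multiple of some $\Lambda Q(\theta y)$ or a nontrivial combination of $\theta^{k}$ and $\theta^{-k}$. Hence $\Phi^2\lesssim\int_1^2\sin^2\mathcal Q(\theta\rho)d\theta$, and (2.6) gives (3.8).

**Corollary 3.2.** *For a small fixed $\delta$, Proposition 3.1 applies to $h=g$. The functions $X=X_g$ and $M=M_g$ satisfy*
$$(X^2)'+cM^2\le CS,\qquad\mu_j^{1/2}|\zeta_j'|\lesssim M+S^{1/2}, \tag{3.9}$$
*where $S=\sum_j\mu_j(|\zeta_j|+\zeta_j^2+q_j)^2$. No smallness of $X$, $\zeta$ or $q$ is assumed.*

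*Proof.* Equation (2.11) has the form (3.2) with $b_j=\iota_j\zeta_j'$ and $F=F_0-\rho^{-2}\mathcal N$, where
$$\mathcal N=k^2\big(f(u)-f(P)-f'(P)g\big)+2(U-k^2\sin^2P)g.$$
By (2.4), Lemma 2.2 and (3.1), $\|F_0\|_*^2\lesssim S$. It remains to prove $\|\rho^{-2}\mathcal N\|_*\lesssim\delta M$.

Put $V=U-k^2\sin^2u$. Then $\Lambda\mathcal N=2V\Lambda g+\mathcal K$, with
$$\mathcal K=k^2\big(f'(u)-f'(P)-f''(P)g\big)\Lambda P+2g\Lambda(U-k^2\sin^2P).$$
By (3.7) and $\|g\|_{L^\infty}=o(1)$, we have $[\mathcal N]_1+[\mathcal K]_1\lesssim\delta^2[g]_1$. Split $\partial_\rho(\rho^{-2}\mathcal N)$ into $F_1=2\rho^{-2}Vg_\rho$ and $F_2=\rho^{-3}(\mathcal K-2\mathcal N)$. The required bound then follows once we show $V^2\lesssim\delta^2\Omega$.

We have $|V|\lesssim\delta^2$ everywhere. Where $\rho\ge\frac12$ or $\Phi\ge\delta$, (3.8) gives $\Omega\gtrsim\delta^2$, which suffices. Elsewhere $U=0$, and the function $\theta\mapsto\sin u(t,\theta r)$ has $H^1(1,2)$ norm $O(\delta)$. The one-dimensional inequality $\|\cdot\|_{L^\infty}^4\lesssim\|\cdot\|_{L^2}^2\|\cdot\|_{H^1}^2$ then gives $V^2=k^4\sin^4u\lesssim\delta^2w$. ∎

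## 4. Modulation estimates

Define the refined velocities
$$p_j=-\frac{\iota_j}{\kappa\mu_j^2}\langle v,\Theta_j\rangle,\qquad v=\dot g+P_s=\dot g-\sum_i\iota_i\zeta_i\Psi_i.$$
The effect of $\boldsymbol g$ on the $j$-th bubble is measured by
$$Y_j=\mu_j^{-2}\int\phi_j|\dot g|+\mu_j^{-1}\Big(\int\rho^{-2}\phi_jg^2\Big)^{1/2}.$$
Since $k\ge3$, Cauchy–Schwarz gives
$$Y_j\lesssim X,\qquad Y_j\lesssim\mu_j^{1/2}M,\qquad\mu_jY_j=o(1). \tag{4.1}$$
Let $\theta_{ij}=(\mu_i/\mu_j)^2$ for $i>j$. For $i\le j$, let $\theta_{ij}$ denote a suitable $o(1)$. Put $e_j=Y_j+\sum_i\theta_{ij}|\zeta_i|$.

**Proposition 4.1.** *If $u$ is $\alpha$-close to a tower, then*
$$|p_j-\zeta_j|\lesssim e_j,\qquad|p_j'-\zeta_j+\zeta_j^2-\sigma_jq_j|\lesssim(1+|\zeta_j|+e_j)e_j+\sum_i\theta_{ij}q_i. \tag{4.2}$$
*Moreover, $p-\zeta$ and $p'-\zeta$ are given by $C^1$ functions of $(a,\zeta,\boldsymbol g)\in\mathbb R^{2J}\times\dot{\mathcal H}^2$. As $|q|+|\zeta|+\|\boldsymbol g\|_{\dot{\mathcal H}^2}\to0$, their derivatives in $a$ and $\zeta$ tend to zero, and their derivatives in $\boldsymbol g$ stay bounded.*

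*Proof.* Equation (2.11) can be written as
$$(\partial_s+\Lambda+1)v+\Lambda P_s=\Delta g-k^2\rho^{-2}(f(P+g)-f(P))+\rho^{-2}\mathcal R.$$
Since $\Lambda+1$ is antisymmetric,
$$\begin{aligned}-\iota_j\kappa\mu_j^2p_j'={}&\big\langle v,(\Lambda+1)\Theta_j-\zeta_j\chi(2\rho)(\Lambda+2)\phi_j\big\rangle+\sum_i\iota_i\zeta_i\langle\Lambda\Psi_i,\Theta_j\rangle+\langle\rho^{-2}\mathcal R,\Theta_j\rangle\\&-\langle g,H_j\Theta_j\rangle-k^2\big\langle\rho^{-2}\{f(P+g)-f(P)-f'(Q_{\mu_j})g\},\Theta_j\big\rangle.\end{aligned} \tag{4.3}$$

We have $\langle\phi_j,\phi_j\rangle=-\langle\Lambda\phi_j,\phi_j\rangle=(\kappa+o(1))\mu_j^2$. For $i\ne j$, (2.4) gives $\langle\phi_i,\phi_j\rangle\lesssim\theta_{ij}\mu_j^2$. Together with (2.6), these prove the first bound in (4.2). With (2.8), they also show that the first line of (4.3) equals $-\iota_j\kappa\mu_j^2(\zeta_j-\zeta_j^2+\sigma_jq_j)$, up to the allowed errors.

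For the second line, $H_j\Theta_j$ is supported in $[\frac12,1]$ and is $O(\mu_j^k)$. Its contribution is thus $O(\mu_j^2Y_j)$. The expression in braces is $(f'(P)-f'(Q_{\mu_j}))g+O(g^2)$, and
$$|f'(P)-f'(Q_{\mu_j})|\lesssim\mu_j^2+\sum_{i\ne j}\phi_i(\phi_i+\phi_j). \tag{4.4}$$
So the last term of (4.3) is bounded by
$$\mu_j^2(Y_j+Y_j^2)+\|g\|_{L^\infty}(\mu_j^2q_j+\mu_{j+1}^2q_{j+1}).$$
This proves (4.2).

Now regard the definition of $p$ and (4.3) as formulas in independent variables $(a,\zeta,\boldsymbol g)$. The estimates above did not use orthogonality.

The bounds (2.6), (2.7) and (4.4) hold for $a$-derivatives too. Hence the $a$-derivatives of both formulas are $O(|\zeta|+|q|+\|\boldsymbol g\|_{\dot{\mathcal H}^2})$. Both formulas are polynomial in $\zeta$, and the inner products computed above show that their $\zeta$-derivatives are $I+o(1)$. Finally, $Y_j\lesssim\|\boldsymbol g\|_{\dot{\mathcal H}^2}$ and (4.4) bound the $\boldsymbol g$-derivatives. ∎

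Put $\Gamma=|p|+|q|$ and $d_j=p_j+\sigma_jq_j$.

**Lemma 4.2** (Slow regime). *Suppose in addition that $p$ is bounded and that $|q|+X=o(1)$. Then*
$$\begin{gathered}\zeta=p+O(X)+o(|p|),\qquad p_j'=p_j-p_j^2+\sigma_jq_j+O(X)+o(\Gamma),\\(X^2)'+cM^2\le C\mu_1\Gamma^2.\end{gathered} \tag{4.5}$$
*If also $p=o(1)$, there are positive constants $C_0,C_1,\vartheta$ such that $\Xi=|d|^2-C_0X^2$ and $\mathcal L=\sum_j\vartheta^j\sigma_jq_j-C_1\Xi$ satisfy*
$$\Xi'\ge c(|d|^2+M^2)-o(|q|^2),\qquad\mathcal L'\le-c(\Gamma^2+M^2). \tag{4.6}$$

*Proof.* By (1.4), smallness of $q$ implies smallness of $\mu_1$ and of all scale ratios. Also $\|\boldsymbol g\|_{\dot{\mathcal H}^1}\lesssim X$, and (4.2) bounds $\zeta$. So we may take $\alpha\to0$ as $|q|+X\to0$. Then (4.5) follows from (3.9), (4.1) and (4.2).

If $p=o(1)$, then $d'=d+O(X)+o(\Gamma)$. With (4.5), this gives the first inequality in (4.6) for large $C_0$.

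Next, insert $\zeta_j=-\sigma_jq_j+O(|d|+X)+o(|q|)$ into (1.4):
$$\sigma_jq_j'\le-(k-2)q_j^2+C\mathbf 1_{j\ge2}\,q_jq_{j-1}+C|q|(|d|+X)+o(|q|^2).$$
For small $\vartheta$, it follows that $(\sum\vartheta^j\sigma_jq_j)'\le-c|q|^2+C(|d|^2+X^2)$. Now take $C_1$ large. ∎

## 5. Asymptotics of arbitrary blow-up solutions

**Proposition 5.1.** *For data in $\mathcal B_J$ and the vertex $T=T_+$, we have $|p|+|q|+X\to0$ as $s\to\infty$. Moreover, $\sigma_j=1$ and $sq_j\to\beta_j$ for every $j$.*

By (1.4), this implies Theorem 1.2, since the modulated scales agree with those of (1.2) up to factors $1+o(1)$.

*Proof.* By (1.2), Sections 2–4 apply on some interval $[s_0,\infty)$, with $\alpha\to0$ as $s\to\infty$.

**Step 1: Monotone quantities for the scales.** Put
$$\mathcal F_j=\sigma_jq_jp_j-\tfrac{k-1}3p_j^3,\qquad Z_j=1+|\zeta_j|+q_j^{1/2},$$
$$L_j=1+e_j+\Big(\sum_i\theta_{ij}q_i\Big)^{1/2}+\sum_{1\le i<j}|\zeta_i|.$$
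Use (1.4), (4.2) and $q_1=o(1)$. Up to errors $O((Z_j+L_j)^3L_j)$, we find
$$\mathcal F_j'=q_j^2-2\sigma_jq_j\zeta_j^2+(k-1)\zeta_j^4,\qquad\mathcal F_j'+\zeta_j\mathcal F_j=q_j^2-\sigma_jq_j\zeta_j^2+\tfrac{2(k-1)}3\zeta_j^4.$$
For $k\ge3$, both right sides are positive definite in $(q_j,\zeta_j^2)$, whatever the sign $\sigma_j$. Hence
$$\min\{\mathcal F_j',\ \mu_j^{-1}(\mu_j\mathcal F_j)'\}\ge cZ_j^4-CL_j^4,\qquad|\mathcal F_j|\lesssim(Z_j+L_j)^3. \tag{5.1}$$

**Step 2: $X\to0$.** Let $\Sigma=\sum\mu_jZ_j^4\gtrsim S$ and $\mathcal F=\sum\mu_j\mathcal F_j$. By (4.1), $\mu_jY_j^4=o(M^2)$. Also $\mu_j\theta_{ij}^2=o(\mu_i)$ for all $i,j$. Thus $\sum\mu_jL_j^4\lesssim\mu_1+o(\Sigma+M^2)$, and (5.1) gives
$$\mathcal F'\ge c\Sigma-C\mu_1-o(M^2),\qquad|\mathcal F|\lesssim\mu_1^{1/4}(\Sigma+M^2)^{3/4}. \tag{5.2}$$

Fix a small $b>0$ and a large $s_1$. For $s_*>s_1$, let $\varphi(s)=e^{b(s-s_*)}\chi(s-s_*)^4$. Below, integrals are over $s\ge s_1$, and $C_u$ is independent of $s_*$. Since $\varphi'\le b\varphi$, (3.9) gives
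$$X(s_*)^2+\int\varphi M^2ds\lesssim C_ue^{-bs_*}+\int\varphi\Sigma\,ds.$$

Next, multiply (5.2) by $\varphi$ and integrate by parts. For any $\varepsilon>0$,
$$|\varphi'\mathcal F|\le\varepsilon\varphi(\Sigma+M^2)+C_\varepsilon\mu_1e^{b(s-s_*)}\mathbf 1_{s\le s_*+2}.$$
Taking $\varepsilon$ small and $s_1$ large, the two estimates combine to
$$X(s_*)^2\lesssim C_ue^{-bs_*}+\int_{s_1}^{s_*+2}e^{b(s-s_*)}\mu_1(s)\,ds.$$
The right side tends to zero as $s_*\to\infty$.

**Step 3: $p$ and $q$ are bounded.** Now $L_j\lesssim1+\sum_{i<j}Z_i+o(|Z|)$. For small $\vartheta$, (5.1) gives
$$\Big(\sum_j\vartheta^j\mathcal F_j\Big)'\ge c|Z|^4-C,\qquad|\mathcal F_j|\lesssim|Z|^3.$$
Test this against the fourth power of a cutoff to a unit interval. We obtain $\int_s^{s+1}|Z|^4\,ds\lesssim1$. Since $|p_j'|+|(q_j^{1/2})'|\lesssim|Z|^2$, both $p$ and $q$ are bounded. Consequently,
$$\zeta_j=p_j+o(1),\qquad p_j'=p_j-p_j^2+\sigma_jq_j+o(1). \tag{5.3}$$

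**Step 4: $p,q\to0$.** We argue by induction on $j$, starting from $q_1\to0$.

Suppose $q_j\to0$, and fix a small $\varepsilon>0$. If $p_j\le-\varepsilon$ at a late time, then (5.3) makes $p_j$ unbounded. If $p_j\ge\varepsilon$ at a late time, this inequality persists, which contradicts $\mu_j\to0$. Hence $p_j\to0$.

Suppose $j\ge2$ and $p_{j-1}\to0$. By (1.4) and (5.3), any limit of time translates of $q_j^{1/(k-2)}$ solves
$$n''=n'+\sigma_jn^{k-1}\quad\text{on }\mathbb R,$$
with $n$ and $n'$ bounded. The quantity $\frac12n'^2-\frac{\sigma_j}kn^k$ has derivative $n'^2$, so $n'\in L^2(\mathbb R)$. It follows that $n'$, $n''$, and then $n$ tend to zero at $\pm\infty$. The monotone quantity thus vanishes at both ends, which forces $n\equiv0$. Hence $q_j\to0$.

**Step 5: Signs and rates.** Now (4.6) holds and $\mathcal L\to0$. Thus
$$\int_s^\infty(\Gamma^2+M^2)\,ds\lesssim\mathcal L\lesssim\Gamma+X.$$
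This gives $\mathcal L'\le-c\mathcal L^2$, so $\mathcal L\lesssim1/s$. Since $|q'|\lesssim\Gamma^2+X^2$, also $|q|\lesssim1/s$.

Next, $\Xi'\ge c\,\Xi-o(s^{-2})$ and $\Xi\to0$. Hence $\Xi\le o(s^{-2})$. Inserting this into (4.5) gives $(X^2)'+cX^2\le o(s^{-2})$. Therefore $X+|d|=o(1/s)$, and $\zeta_j=-\sigma_jq_j+o(1/s)$.

The functions $m_j=sq_j$ are positive and bounded. By (1.4),
$$\frac{d\log m_1}{d\log s}=1-(2k-2)m_1+o(1),$$
so $m_1\to\beta_1$. If $\sigma_{j-1}=1$ and $m_{j-1}\to\beta_{j-1}$, then
$$\frac{d\log m_j}{d\log s}=1+k\beta_{j-1}-(k-2)\sigma_jm_j+o(1).$$
Boundedness forces $\sigma_j=1$, and then $m_j\to\beta_j$. ∎

## 6. Dynamics near a bubble tower

From now on the signs alternate. Fix a large $K$, to be chosen in Proposition 6.3, and then a small $\eta$. Let $\mathcal C=[-K,\frac12]^J$. Data at a time $t_0<T$ are *admissible* for the vertex $T$ if they are close to a tower and
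$$p\in\mathcal C,\qquad|q|+\|\boldsymbol g\|_{\dot{\mathcal H}^2}<\eta^2.$$

### 6.1. Exit or trapping

**Proposition 6.1.** *For admissible data, $|q|\lesssim_K\eta^2$ and $X=o(1)$ as long as $p\in\mathcal C$. Also, $|p|$ is increasing whenever $|p|\ge\eta$. Exactly one of the following holds.*

- *(Exit) The vector $p$ reaches $\partial\mathcal C$ in finite time. This is an open condition on the admissible data and the vertex, and the exit point depends continuously on both.*
- *(Trapped) For all $s\ge s_0$, we have $|p|<\eta$ and $X\lesssim\eta$. Moreover, $\int_{s_0}^\infty M^2ds\lesssim\eta^2$, and the solution blows up at time $T$ with exactly $J$ bubbles.*

*Proof.* We bootstrap the bounds
$$|q|\le\eta^{3/2},\qquad X\le\eta^{1/(4k)}\max(\eta,|p|).$$
They keep the solution $o(1)$-close to a tower, with $\zeta$ bounded. In particular, the solution continues to exist. Since $1-p_j\ge\frac12$, (4.5) gives $|p|'\ge|p|/4$ whenever $|p|\ge\eta$. So there is at most one period with $|p|\le\eta$, followed by at most one period of exponential growth.

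In the first period, integrate (4.6). Since all $\sigma_j=1$, we get
$$|q|+X^2+\int_{s_0}^s(\Gamma^2+M^2)\,ds\lesssim\eta^2.$$
In the second period, $\int|\zeta|\,ds\lesssim_K1$, so (1.4) preserves $|q|\lesssim_K\eta^2$. In both periods $\mu_1\lesssim_K\eta^{1/(k-1)}$, and (4.5) gives
$$X\lesssim_K\eta^2+\eta^{1/(2k-2)}\max(\eta,|p|).$$
This closes the bootstrap.

On each face of $\mathcal C$, the component $p_j'=p_j-p_j^2+o(1)$ points strictly outward. This proves the statements about exit.

If there is no exit, the first period lasts forever. The integral bound and (4.5) then give $p,q,X\to0$. So the energy in the cone tends to $JE[(Q,0)]$. Hence $T_+=T$, and there are $J$ bubbles. ∎

### 6.2. Difference of two trapped solutions

For two solutions $u$ and $\tilde u$, a hat denotes the difference of corresponding quantities, as in $\hat a=\tilde a-a$.

**Proposition 6.2.** *Let $u$ and $\tilde u$ be trapped from time $s_0$, with the same vertex and signs, and let $|\hat a(s_0)|\le\frac12$. Then, at time $s_0$,*
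$$|\hat p|\lesssim|\hat a|+\|\hat{\boldsymbol g}\|_{\dot{\mathcal H}^2}. \tag{6.1}$$

*Proof.* We work on the interval starting at $s_0$ on which $|\hat a|\le1$.

**Step 1: Orthogonality.** Choose $c_j$ so that $h=\hat g-\sum c_j\Psi_j$ is orthogonal to every $\mathcal Z_j$. This means
$$\sum_i\mathsf m_{ji}c_i=\mu_j^{-2}\langle\tilde g,\mathcal Z_j-\tilde{\mathcal Z}_j\rangle.$$
Applying (2.9) to this system and to its derivative gives
$$|c_j|\lesssim|\hat a|\min(\mu_j\tilde X,\mu_j^{3/2}\tilde M),\qquad|c_j'|\lesssim(|\hat a|+|\hat\zeta|)\tilde X.$$
Consequently,
$$\|\boldsymbol h-\hat{\boldsymbol g}\|_{\dot{\mathcal H}^2}=o(|\hat a|+|\hat\zeta|),\qquad\|\rho^{-3/2}|h-\hat g|_{-1}\|_{L^2}\lesssim|\hat a|\tilde M. \tag{6.2}$$

**Step 2: The equation for $h$.** Subtract the two equations (2.11). Then $h$ solves (3.2) with $b_j=\iota_j\hat\zeta_j'-c_j''$. We list the terms of $F$, up to sign, and bound their $\|\cdot\|_*$ norms by (3.1).

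- The term $\sum\iota_j\tilde\zeta_j'\hat\Psi_j$ is $O(|\hat a|(\tilde M+o(1)))$, by (3.9).
- The term $\hat F_0$ is $o(|\hat a|+|\hat\zeta|)$, by Lemma 2.2.
- The linear terms are $2\rho^{-2}(U-k^2\sin^2P)\hat g$ and $k^2\rho^{-2}(f'(\tilde P)-f'(P))\tilde g$. Since $|g|\lesssim\rho X$, (3.8) gives $\Phi^2\lesssim\Omega$. Also $[f'(\tilde P)-f'(P)]_1\lesssim|\hat a|\Phi$. By (3.7) and (6.2), these terms are $O(\delta M_h+|\hat a|\tilde M)$.
- The difference of the quadratic remainders $k^2\rho^{-2}(f(P+g)-f(P)-f'(P)g)$ is $o(|\hat a|+\|\hat g\|_{\dot H^2})$ in $\dot H^1$. This follows from $\|\rho^{-1}g\|_{L^\infty}\lesssim\|g\|_{\dot H^2}$.
- The operator in (3.2) maps $c_j\Psi_j$ to $c_j''\Psi_j$ plus a remainder with $[\,\cdot\,]_2\lesssim(|c_j'|+|c_j|(\mu_j^{-2}+\rho^{-2}))\phi_j$. This remainder is $O(|c_j'|+\mu_j^{-3/2}|c_j|)$.

Put $N=|\hat a|+|\hat p|+X_h$. Since $\log q$ is affine in $a$, the last part of Proposition 4.1 applies along the segment joining the two states. Together with (6.2), it gives
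$$\hat\zeta=\hat p+O(X_h)+o(N),\qquad\hat p'=\hat p+O(X_h)+o(N).$$
With $\delta$ fixed small enough, Proposition 3.1 gives
$$(X_h^2)'\lesssim(\tilde M^2+o(1))N^2.$$

**Step 3: An invariant cone.** We may assume $\hat p(s_0)\ne0$. For a large constant $D$, let
$$\varrho=\big(|\hat a-\hat p|^2+D^2X_h^2\big)/|\hat p|^2.$$
As long as $\varrho\le5$, we have $|\hat a|\lesssim\eta$ and $X_h\lesssim|\hat p|/D$. Since $\hat a'=\hat\zeta$, Step 2 then gives
$$(|\hat p|^2)'\ge|\hat p|^2,\qquad\varrho'\le-\varrho+1+CD^2\tilde M^2.$$

Suppose $\varrho(s_0)\le4$. Because $\int\tilde M^2ds\lesssim\eta^2$, the bound $\varrho\le5$ holds forever. Then $\hat p$ grows exponentially, which contradicts trapping. Hence $\varrho(s_0)>4$. Since $X_h(s_0)\lesssim\|\hat{\boldsymbol g}(s_0)\|_{\dot{\mathcal H}^2}+o(N)$, this proves (6.1). ∎

### 6.3. Early collapse of the innermost bubble

**Proposition 6.3.** *Let $J\ge2$. If $K$ is large and $\eta$ is small, a solution that exits at $p=(0,\dots,0,-K)$ blows up with exactly one bubble.*

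*Proof.* Let $s_1$ be the exit time and $\nu=\mu_J(s_1)=o(1)$. Put
$$R=-p_J,\qquad W^2=1+X^2+\sum_{j<J}p_j^2,\qquad W_*=R^{1/2}+\nu^{1/(3k)}R.$$
We follow the solution until $R=1/\nu$, under the bootstrap assumptions
$$|q|\le\eta,\qquad\mu_J\le2\nu,\qquad R\ge K/2,\qquad W\le W_*,\qquad\|(g,\dot u)\|_{\dot{\mathcal H}^1}\le\alpha_0.$$
Here $\alpha_0$ is a small fixed constant. The quantities $X$ and $\zeta$ may become large. We therefore use (3.9) and (4.2), whose constants do not depend on $K$.

**Step 1: The energy norm.** The energy in the cone is at most its value $JE[(Q,0)]+o(1)$ at time $s_1$. Expanding it around $\mathcal Q$ gives
$$\|\dot u\|_{L^2}^2+\int\big(g_\rho^2+k^2\rho^{-2}f'(\mathcal Q)g^2\big)\le o(1)+C\|g\|_{\dot H^1}^3.$$
Choose $\rho_1\in[\mu_1^{1/2},1]$ with $g(\rho_1)=o(\|g\|_{\dot H^1})$. On $[\rho_1,1]$ the quadratic form is coercive, because $f'(\mathcal Q)=1+o(1)$ there. On $(0,\rho_1]$ it is coercive by (2.2), applied after extending $g$ by $g(\rho_1)\rho_1/\rho$.

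Thus $\|(g,\dot u)\|_{\dot{\mathcal H}^1}=o(1)$, and the solution stays $o(1)$-close to a tower.

**Step 2: The parameters.** For $j<J$, (2.4) gives $\theta_{Jj}\lesssim\nu^{4/k}$. Also $W_*\lesssim K^{-1/2}R$. From (4.1) and (4.2), we obtain
$$|\zeta_j|\lesssim W_*,\qquad|p_j'|\lesssim W_*^2\qquad(j<J),$$
$$-\zeta_J=(1+O(K^{-1/2}))R,\qquad R'=(1+O(K^{-1/2}))R^2.$$
For large $K$, it follows that $R$ increases, $\mu_J$ decreases, and $(\log(\mu_JR))'\le\frac12(\log R)'$. Hence
$$\mu_JR\le(K\nu)^{1/2}\le\nu^{1/k}.$$

Together with $\mu_j|\zeta_j|=o(1)$, this gives $S\lesssim W_*^3$. Therefore
$$(W^2)'\lesssim W_*^3\lesssim K^{-1/2}(W_*^2)'.$$
For large $K$, this improves the bound on $W$ to $W\le W_*/2$. Finally,
$$\int W_*\,ds\lesssim\int_K^{1/\nu}W_*R^{-2}dR\lesssim1.$$
So $\mu_j\simeq\mu_j(s_1)$ for $j<J$, and $|q|\lesssim_K\eta^2$. The bootstrap closes, and $R$ reaches $1/\nu$ at some time $t_2<T$.

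**Step 3: A new vertex.** At time $t_2$, put $\tau_2=\tau/(1-\zeta_J)\simeq\nu\tau$. Consider the vertices $t_2+\ell\tau_2$ with $\ell\in[\frac34,\frac54]$.

The outer bubbles lie far outside the new cones, since $\nu/\mu_{J-1}=o(1)$. Passing to the new variables multiplies $\dot{\mathcal H}^2$ norms by $O(\nu)$, and $\nu W_*=o(1)$. By (2.6) and (2.10), in the new variables we have
$$\big\|\boldsymbol u-\iota_J(Q_{\bar\mu},\ell\Lambda Q_{\bar\mu})\big\|_{\dot{\mathcal H}^2}=o(1),\qquad\bar\mu=\frac{\lambda_J}{\ell\tau_2}\simeq\mu_JR=o(1).$$

Now decompose with one bubble. The orthogonality condition changes $\log\bar\mu$ by $o(\bar\mu)$, which costs $o(1)$ in $\dot H^2$. Then (2.10) gives
$$q+\|\boldsymbol g\|_{\dot{\mathcal H}^2}=o(1),\qquad p=1-\ell+o(1).$$

Apply Proposition 6.1 with $J=1$, its constants having been fixed beforehand. The vertices with $\ell=\frac34$ and $\ell=\frac54$ lead to exits at opposite ends of $\mathcal C$. By connectedness, the solution is trapped for some intermediate vertex. It therefore blows up with one bubble. ∎

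## 7. Proof of the main theorem

### 7.1. Stability of one-bubble blow-up

Let $u$ have data in $\mathcal B_1$, and let $T=T_+$. By Proposition 5.1, $u$ is admissible and trapped from some time $t_0$. By continuity, $\boldsymbol u(t_0)$ is admissible for every vertex $T'\in[T-\varepsilon,T+\varepsilon]$ when $\varepsilon$ is small. For $T'\ne T$ the solution must exit, since it does not blow up at time $T'$.

We determine the side of exit. For both vertices $T$ and $T'$, we have $\dot u=\iota_1(1-p)\phi_1+o(1)$ in $\dot H^1\subset L^\infty$. The two scales $\lambda_1$ agree up to a factor $1+o(1)$. Evaluate $u_t$ at $r=\lambda_1$ at the exit time $t$. This gives
$$\frac{T'-t}{T-t}=1-p_{\rm exit}+o(1).$$
So the exit is at $\frac12$ for $T'=T-\varepsilon$, and at $-K$ for $T'=T+\varepsilon$.

Both exits persist for nearby data, and so does admissibility for all intermediate vertices. Each nearby solution is therefore trapped for some vertex within $\varepsilon$ of $T$. This proves Theorem 1.1(1).

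### 7.2. The manifolds of bubble towers

Fix $T$, $t_0<T$, alternating signs and an energy bound. Let $\mathcal O$ be the open set of admissible data at time $t_0$ with energy below this bound and
$$|q|+\|\boldsymbol g\|_{\dot{\mathcal H}^2}<\eta^3,\qquad|p|<\eta.$$
For $\boldsymbol v\in\mathcal O$, let $\boldsymbol e_j$ be the perturbation $(u,\dot u)=(0,-\iota_j\chi\Psi_j)$. Here $\Psi_j$ is extended to $\rho>1$ by (2.5).

Adding $\xi\cdot\boldsymbol e$ to $\boldsymbol v$ leaves $a$ and $g$ unchanged. By (2.9) and (2.10), it changes $\zeta$, $\dot g$ and $p$ linearly in $\xi$, with
$$|\hat\zeta-\xi|+\|\hat{\boldsymbol g}\|_{\dot{\mathcal H}^2}\lesssim\eta^3|\xi|,\qquad\hat p=\xi+o(|\xi|). \tag{7.1}$$
By continuity, (7.1) also holds at all $\tilde{\boldsymbol v}$ near $\boldsymbol v$, with the same $\boldsymbol e_j$. Hence $p$ is an affine coordinate on the plane $\tilde{\boldsymbol v}+\operatorname{span}(\boldsymbol e_j)$, and all data in this plane with $p\in\mathcal C$ are admissible.

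At least one of these data is trapped. Otherwise, the exit map would be a continuous retraction of $\mathcal C$ onto $\partial\mathcal C$. At most one is trapped, by (6.1) and (7.1). Write it as $\tilde{\boldsymbol v}+\xi(\tilde{\boldsymbol v})\cdot\boldsymbol e$.

The decomposition is $C^1$ in the data. So (6.1) and (7.1) also give
$$|\xi(\tilde{\boldsymbol v}_1)-\xi(\tilde{\boldsymbol v}_2)|\le C_{\boldsymbol v}\|\tilde{\boldsymbol v}_1-\tilde{\boldsymbol v}_2\|_{\mathcal X}.$$
Thus the trapped data in $\mathcal O$ are locally a Lipschitz graph over a closed complement of $\operatorname{span}(\boldsymbol e_j)$. This graph has codimension $J$.

Pull these manifolds back to time $0$ by the flow. Take the union over rational $t_0\in[0,T)$, integer energy bounds and both choices of $\iota_1$. By Propositions 5.1 and 6.1, the union is exactly $\{\boldsymbol u_0\in\mathcal B_J:T_+=T\}$.

To see that this set is nonempty, take $t_0=0$. Choose $\boldsymbol v$ with $\boldsymbol g=0$, $\zeta=0$ and $q$ very small. Extend it outside the cone to an element of $\mathcal X$, with energy bounded in terms of $k$, $J$ and $m$. The plane through $\boldsymbol v$ contains trapped data. This proves Theorem 1.1(3).

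### 7.3. Density of one-bubble blow-up

Let $u$ have data in $\mathcal B_J$ with $J\ge2$, and let $T=T_+$. By Proposition 5.1, for some $t_0$ the data $\boldsymbol v=\boldsymbol u(t_0)$ lie in $\mathcal O$ and are trapped. Let $p^*$ be the coordinate of $\boldsymbol v$ in the plane of Section 7.2.

Every other point of $\mathcal C$ exits. The exit map
$$\Pi:\mathcal C\setminus\{p^*\}\to\partial\mathcal C$$
is continuous and equals the identity on $\partial\mathcal C$. For $0<\varepsilon\le1$, the map
$$\partial\mathcal C\ni p\longmapsto\Pi\big(p^*+\varepsilon(p-p^*)\big)\in\partial\mathcal C$$
is therefore homotopic to the identity. It has degree one, so it is onto.

Hence there are data arbitrarily close to $\boldsymbol v$ whose solutions exit at $(0,\dots,0,-K)$. By Proposition 6.3, these solutions blow up with one bubble. By continuous dependence, they extend back to time $0$, and their initial data converge to $\boldsymbol u(0)$ in $\mathcal X$.

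Thus $\mathcal B\subset\overline{\mathcal B_1}$. Since $\mathcal B_1$ is open, its boundary is nowhere dense. This proves Theorem 1.1(2). ∎
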